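\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Su}{\mathcal{S}u(3)}
\newcommand{\pan}{\mathfrak{p}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rep}{Rep}
\title{An Exotic Quantum Group on the $C^*$-algebra of Quantum $SU(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compact quantum group whose $C^*$-algebra is $\T^2$-equivariantly isomorphic to $C(SU_q(3))$, and thus to the $C^*$-algebra of Giselsson's $2$-graph, but which is not a $q$-deformation of a Lie group, twisted or otherwise. It is built from the Fano plane and the Fourier transform over $\mathbb F_2$. It has the Frobenius group of order $21$ as a quotient, its Hopf algebra contains non-unitary isometries, and its representation category has property (T). Over any finite field, the construction gives an infinite rigid $C^*$-tensor category with property (T).
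\end{abstract}

\section{Introduction}

The $C^*$-algebra of a $q$-deformed compact Lie group does not depend on $q\in(0,1)$. This was found by Woronowicz for $SU(2)$~\cite{wor}, by Nagy for $SU(3)$~\cite{nagy}, and by Giselsson in general~\cite{gis1}. In low rank the algebra also has a combinatorial model: it comes from a directed graph for $SU(2)$~\cite{hs}, and from a $2$-graph $\Su$ with six vertices for $SU(3)$~\cite{gis2}. So all the quantum groups $SU_q(3)$ are group laws on one non-commutative space $C^*(\Su)$.

One may then ask how much of the quantum group this space remembers. Classically it remembers everything, since a compact group homeomorphic to $SU(3)$ is a Lie group and is isomorphic to $SU(3)$~\cite{sch}. The analogous statement would be that every compact quantum group structure on $C^*(\Su)$ is some $SU_q(3)$, up to a twist.

In this paper we show that this is false. We construct a compact matrix quantum group $\E$ with
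$$C(\E)\cong C^*(\Su)\cong C(SU_q(3)),$$
where the isomorphisms respect right translation by the maximal torus. Yet $\E$ has the non-abelian group of order $21$ as a quotient, its Hopf algebra $\C[\E]$ embeds in no Noetherian ring, and it contains no $SU_q(2)$. Like $SU_q(3)$, it is coamenable and not of Kac type, and $\Rep\E$ has property (T). The precise statement is Theorem~\ref{main}.

We start from the flags in the projective plane over a finite field $k$. To the group $PGL_3(k)$ we adjoin objects that implement the Fourier transform between opposite unipotent radicals. This gives, for every $k$, an infinite tensor category with property (T). When $k=\mathbb F_2$, there is a subgroup acting simply transitively on the flags, and it turns the category into a quantum group. The algebra $C(\E)$ is generated by a finite-dimensional algebra and two commuting isometries, and the edges of $\Su$ can be read off from orbits of flags in the Fano plane. The quantum group is explicit. The last step of the isomorphism uses extension theory, as in~\cite{nagy,gis2}, and is not constructive.

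Several earlier investigations are close to this one. The limit $q\to0$ of any compact semisimple quantum group is a higher-rank graph algebra, by Matassa and Yuncken~\cite{my}; see also~\cite{sy}. Giri and Pal~\cite{gp} showed that the limiting coproduct for $SU(3)$ gives only a quantum semigroup. Obstructions to quantum group structures on type I algebras were found in~\cite{ks,cks}. Neshveyev and Yamashita~\cite{ny1} proved that a non-Kac compact quantum group with the fusion rules and dimensions of $SU(n)$ is a twisted $q$-deformation. Our example shows that their hypothesis cannot be replaced by one on the $C^*$-algebra. Property (T) for $\Rep SU_q(3)$ is due to Arano and Popa--Vaes~\cite{ar,pv}. Vaes and Valvekens~\cite{vv} used finite projective planes to construct quantum groups whose duals have property (T); theirs are of Kac type and are not coamenable.

We also borrow some known ideas. The use of a Fourier transform as an object of a tensor category comes from Tambara and Yamagami~\cite{ty}. Bundles over pairs of points are the setting of Hayashi's face algebras~\cite{ha}, and the passage from an exact factorization to a Hopf algebra goes back to Kac~\cite{kac}. Our proof of property (T) is the angle argument of Dymara and Januszkiewicz~\cite{dj}.

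\subsection{The $2$-Graph and Extensions by the Compacts}\label{prelim}

We rename the vertices $AX,AY,BX,BZ,CY,CZ$ of~\cite{gis2} as $123,213,132,231,312,321$. Each vertex of $\Su$ has a red and a blue loop. The other edges are
$$
\begin{array}{ll}
\text{red:}& 321\to231,\quad 321\to213,\quad 231\to213,\quad 312\to213,\quad 312\to132,\quad 132\to123,\\
\text{blue:}& 321\to312,\quad 321\to132,\quad 312\to132,\quad 231\to132,\quad 231\to213,\quad 213\to123.
\end{array}
$$
Once $321$ is deleted, the factorization rules are forced, except for $231\to213$ and $312\to132$. In both of these cases, composing from right to left, they are
\begin{equation}\label{rules}
\begin{aligned}
(\text{red loop})(\text{blue edge})&=(\text{blue loop})(\text{red edge}),\\
(\text{red edge})(\text{blue loop})&=(\text{blue edge})(\text{red loop}).
\end{aligned}
\end{equation}
Put $A_0=C^*(\Su)$, with vertex projections $P_w$. The gauge action multiplies red edges by $t_1$ and blue edges by $t_2$. By~\cite{gis2}, $A_0\cong C(SU_q(3))$ for all $q\in(0,1)$, and the gauge action corresponds to right translation. Hence $A_0$ is of type I and its finite-dimensional irreducible representations are characters~\cite{kors}. So every non-zero quotient of $A_0$ has a character.

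Let $s$ be the unilateral shift and $p=1-ss^*$. By~\cite{gis2}, there is an irreducible representation of $A_0$ on $\ell^2(\mathbb N)^{\otimes3}$ in which the sums of the edges with a given label are
\begin{equation}\label{ops}
\begin{array}{lll}
\hat A=1\otimes s\otimes1,&\hat B=1\otimes p\otimes s,&\hat C=1\otimes p\otimes p,\\
\hat X=s\otimes1\otimes s,&\hat Y=s\otimes1\otimes p+p\otimes s\otimes s^*,&\hat Z=p\otimes p\otimes1.
\end{array}
\end{equation}
The original name of a vertex lists the labels of its red and blue loops. Its projection is the product of the two corresponding range projections.

We will use the following standard consequence of Voiculescu's theorem, see~\cite[\S15]{bl}. Here $\K$ denotes the compact operators.

\begin{lem}\label{bdf}
Let $B$ be a separable nuclear unital $C^*$-algebra with a character. Two unital embeddings of $B$ into the Calkin algebra with the same class in $K^1(B)=\mathrm{Ext}(B)$ are conjugate by a unitary of the Hilbert space.
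\end{lem}

\section{An Exotic Group Law on $C^*(\Su)$}

There are three steps:
\begin{enumerate}[$(i)$]
\item Construct $\E$, together with enough representations of $C(\E)$ (\S\ref{bundles}--\S\ref{group}).
\item Find the $2$-graph inside $C(\E)$ and prove that $C(\E)\cong A_0$ (\S\ref{isoms}--\S\ref{iso}).
\item Prove property (T) (\S\ref{propT}).
\end{enumerate}

\subsection{Bundles over Pairs of Flags}\label{bundles}

Let $k$ be a field with $\kappa$ elements and $\psi$ a non-trivial additive character of $k$. Let $G=PGL_3(k)$, and let $X$ be the set of flags in $k^3$. We write $ijl$ for the flag $\ip{e_i}\subset\ip{e_i,e_j}$, let $W$ be the set of these six \emph{coordinate flags}, and put $o=123$. A root $\alpha=\varepsilon_i-\varepsilon_j$ has the root group $U_\alpha=U_{ij}=1+kE_{ij}$. The root groups fixing $ijl$ are $U_{ij}$, $U_{il}$ and $U_{jl}$.

Let $\Omega=\{\pm\varepsilon_1,\pm\varepsilon_2,\pm\varepsilon_3\}\subset\Z^3/\Z(1,1,1)$. For $\lambda=\pm\varepsilon_i$, let $L_\lambda\subset G$ be the stabilizer of the decomposition $k^3=\ip{e_i}\oplus\ip{e_j,e_l}$. A subspace is \emph{split} if it is a sum of subspaces of the two summands, and $X^\lambda$ is the set of flags of split subspaces. Let $N_\lambda\cong k^2$ be the product of the $U_\alpha$ with $\ip{\alpha,\lambda}=1$. The groups $N_\lambda$ and $N_{-\lambda}$ are dual under
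$$\ip{n,m}=\psi\big(\mathrm{tr}((n-1)(m-1))\big).$$
The following facts are elementary. The last one reduces to $z\in W$ by the second.
\begin{enumerate}[(F1)]
\item Each $N_\lambda$-orbit of subspaces, or of flags, contains exactly one split element.
\item If $\ip{\alpha,\lambda}=0$, then $X^\lambda$ is the disjoint union of the orbits $U_\alpha w$, $w\in W$.
\item The stabilizers of $z\in X^\lambda$ in $N_\lambda$ and in $N_{-\lambda}$ are each other's annihilators.
\end{enumerate}

A \emph{bundle} is a Hilbert space $H=\bigoplus_{x,y\in X}H_{x,y}$. The tensor product of bundles is given by $(H\otimes H')_{x,z}=\bigoplus_yH_{x,y}\otimes H'_{y,z}$, and its unit $I$ is $\ell^2(X)$ placed on the diagonal. An operator has \emph{type} $(g,g')\in G\times G$ if it maps each fibre $(x,y)$ into the fibre $(gx,g'y)$. A \emph{bundle map} is an operator of type $(1,1)$.

For $z\in X^\lambda$, let $V_{\lambda,z}$ be a copy of the irreducible representation of the Heisenberg relations
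$$nm=\ip{n,m}mn,\qquad n\in N_\lambda,\ m\in N_{-\lambda}.$$
By (F3), it contains a unit vector $v_z$ fixed by both stabilizers of $z$, and the vectors $nmv_z$ form an orthonormal basis as $n,m$ run over coset representatives. We put $nmv_z$ in the fibre $(nz,mz)$ and define
$$V_\lambda=\bigoplus_{z\in X^\lambda}V_{\lambda,z},\qquad d(a)=|N_\lambda z|\quad\text{for }a\in V_{\lambda,z}.$$
The fibres of $V_\lambda$ have dimension at most one. The operators $n$ and $m$ have types $(n,1)$ and $(1,m)$. If $\sigma$ is a permutation matrix and $g\in\sigma L_\lambda$, then $nmv_z\mapsto(gng^{-1})(gmg^{-1})v_{gz}$ is a unitary $V_\lambda\to V_{\sigma\lambda}$ of type $(g,g)$. We call these three kinds of operators the \emph{basic symmetries}. In particular, every root group acts on every $V_\lambda$.

There is an anti-unitary $a\mapsto\bar a$ from $V_\lambda$ to $V_{-\lambda}$ that fixes each $v_z$ and commutes with $N_{\pm\lambda}$. It transposes the fibres, and $d(\bar a)=\kappa^2/d(a)$. All these definitions are invariant under permutations of the coordinates and under the duality $g\mapsto(g^t)^{-1}$, $\lambda\mapsto-\lambda$.

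Suppose that $\lambda$, $\mu$ and $\nu=\lambda+\mu$ lie in $\Omega$, so that $\lambda-\mu$ is a root. For $x\in U_\alpha$, define an operator on $V_\lambda\otimes V_\mu$ by
$$
\hat x=\begin{cases}x\otimes1,&\text{if }(\ip{\alpha,\lambda},\ip{\alpha,\mu})=(1,0),\\
1\otimes x,&\text{if }(\ip{\alpha,\lambda},\ip{\alpha,\mu})=(0,-1),\\
x\otimes x,&\text{otherwise.}\end{cases}
$$
For $\alpha=\mu-\lambda$ these are bundle maps, and we let $P$ be their average. For the other roots, $\hat x$ has the type that $x$ has on $V_\nu$.

\begin{lem}\label{iota}
The projection $P$ commutes with every $\hat x$. There is an isometric bundle map $\iota=\iota_{\lambda,\mu}:V_\nu\to V_\lambda\otimes V_\mu$ such that $\iota v_w$ is a positive multiple of $P(v_w\otimes v_w)$ for $w\in W$, and $\iota x=\hat x\iota$ for $x\in U_\alpha$, $\alpha\neq\mu-\lambda$.
\end{lem}

\begin{proof}
By symmetry we take $(\lambda,\mu)=(\varepsilon_1,\varepsilon_2)$. For $x_{ij}\in U_{ij}$ we have $\hat x_{13}=x_{13}\otimes1$, $\hat x_{32}=1\otimes x_{32}$, and $\hat x_{ij}=x_{ij}\otimes x_{ij}$ otherwise. We compute commutators in each factor. The operators $\hat x_{12}$ and $\hat x_{21}$ commute, because the two Heisenberg scalars cancel. The only pairs that do not commute give
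$$[\hat x_{12},\hat x_{23}]=\widehat{[x_{12},x_{23}]},\qquad[\hat x_{31},\hat x_{12}]=\widehat{[x_{31},x_{12}]},\qquad[\hat x_{23},\hat x_{31}]=\widehat{[x_{23},x_{31}]},$$
$$[\hat x_{13},\hat x_{31}]=\ip{x_{13},x_{31}},\qquad[\hat x_{23},\hat x_{32}]=\ip{x_{23},x_{32}}.$$
So $P$ commutes with all $\hat x$. As $[x_{23},x_{31}]\in U_{21}$, the third commutator is trivial on the range of $P$. There the operators therefore represent the semidirect product of $U_{12}$ with the Heisenberg group of $N_{\pm\nu}$.

By (F1) and (F2), as a representation of this group, $V_\nu$ is the sum of the representations induced from the lines $\C v_w$, $w\in W$. The stabilizer of $\C v_w$ is generated by the scalars and the root groups fixing $w$. These root groups fix $P(v_w\otimes v_w)$. This vector is non-zero, since $U_{21}$ either fixes $v_w\otimes v_w$ or moves it to orthogonal vectors. We get an equivariant bundle map $\iota$, which after normalization is isometric on every fibre.
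\end{proof}

\subsection{Modules}\label{modules}

Let $H$ be a bundle with a unitary action of $G$ in which each $g$ has type $(g,g)$. Suppose that we are given unitary bundle maps
$$u^\lambda:H\otimes V_\lambda\to V_\lambda\otimes H,\qquad\lambda\in\Omega.$$
We write $u^\lambda(h\otimes b)=\sum_aa\otimes u^\lambda_{a,b}h$, where $a$ runs over an orthonormal basis compatible with the fibres. If $a$ and $b$ lie in the fibres $(x,y)$ and $(x',y')$, then the \emph{coefficient} $u^\lambda_{a,b}$ maps $H_{x,x'}$ to $H_{y,y'}$.

For $g\in G$, let $I_g$ be the bundle with one basis vector $b_x$ in each fibre $(gx,x)$, and define $u^{I_g}$ by the coefficients $u_{b_x,b_y}=g^{-1}:H_{gx,gy}\to H_{x,y}$. A \emph{word} is a tensor product of bundles $V_\lambda$ and $I_g$. We extend $u$ to words by $u^{Y\otimes Y'}=(1\otimes u^{Y'})(u^Y\otimes1)$, that is,
\begin{equation}\label{prod}
u^{Y\otimes Y'}_{a\otimes a',b\otimes b'}=u^{Y'}_{a',b'}u^Y_{a,b}.
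\end{equation}
An operator $\xi:Y\to Y'$ of type $(g,g')$ is an \emph{intertwiner} if $u^{Y'}(g\otimes\xi)=(\xi\otimes g')u^Y$, that is,
\begin{equation}\label{int}
u^{Y'}_{a,\xi b}\,g=g'\,u^Y_{\xi^*a,b}.
\end{equation}
Intertwiners are closed under composition and adjoints, and under tensor products when the types match.

\begin{defn}
We call $(H,u)$ a \emph{module} if
\begin{enumerate}[(M1)]
\item the basic symmetries are intertwiners,
\item $u^{-\lambda}_{\bar a,\bar b}=(d(b)/d(a))^{1/2}(u^\lambda_{a,b})^*$ for all basis vectors $a,b\in V_\lambda$,
\item the maps $\iota_{\lambda,\mu}$ are intertwiners.
\end{enumerate}
\end{defn}

By (M2) and unitarity of $u^{-\lambda}$, we have $\sum_bd(b)^{1/2}u^{-\lambda}_{\bar a',\bar b}u^\lambda_{a,b}=d(a)^{1/2}\delta_{a,a'}$. This says that the bundle map $I\to V_\lambda\otimes V_{-\lambda}$ given by the vector
\begin{equation}\label{cup}
\sum_ad(a)^{1/2}\,a\otimes\bar a
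\end{equation}
is an intertwiner. The tensor product of two modules is again a module, with coefficients
\begin{equation}\label{cop}
\sum_cu_{a,c}\otimes u'_{c,b}.
\end{equation}

If $z\in L_\lambda\sigma o$ for a permutation $\sigma$, we give $V_{\lambda,z}$ the \emph{weight} $\sigma^{-1}\lambda$. The basic symmetries and the maps $\iota$ preserve weights, and $a\mapsto\bar a$ changes their sign. We identify the dual of $\Z^3/\Z(1,1,1)$ with $\T^2$ using the basis $\varepsilon_3,-\varepsilon_1$. Each $t\in\T^2$ then gives a module $\chi_t$, in which $H=I$ and $u^\lambda$ multiplies a vector by the value of $t$ at its weight.

\subsection{Construction of Two Infinite-Dimensional Modules}

We now construct the analogues of Soibelman's two elementary representations. A \emph{panel} is the set of flags containing a given subspace. There are two kinds of panels, according to the dimension of the subspace, and each panel is a projective line over $k$.

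\begin{prop}\label{panel}
For each kind of panel there is a module $H$ such that $H_{x,y}\ne0$ exactly when $x$ and $y$ lie in a common panel of that kind.
\end{prop}

\begin{proof}
For distinct $x,y$ in a panel $\pan$, let $H_{x,y}=\C h_{x,y}$. Let $T_x\cong k$ be the translation group of the affine line $\pan\setminus\{x\}$, and put
$$H_{x,x}=\ell^2_0(\pan\setminus\{x\})\oplus\bigoplus_{j\geq1}\ell^2(\widehat{T_x}\setminus\{1\}),$$
where $\ell^2_0$ denotes the functions with sum zero. The group $G$ acts on $H$ by transport of structure. We write $Y|_\pan$ for the restriction of a bundle $Y$ to $\pan\times\pan$.

\emph{Definition of $u^\lambda$.} The bundle $V_\lambda$ is supported on the sets $n\pan\times m\pan$, where $\pan$ meets $X^\lambda$. By (F1), it is enough to define $u^\lambda$ over $\pan\times\pan$, compatibly with the stabilizers of $\pan$ in $N_{\pm\lambda}$, and to extend it by equivariance. After applying an element of $L_\lambda$, the panel contains two coordinate flags, exchanged by the reflection in a root $\alpha$. The stabilizers of $\pan$ in $N_{\pm\lambda}$ are products of root groups, and those other than $U_{\pm\alpha}$ act trivially on $H|_\pan$ and $V_\lambda|_\pan$.

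If $\ip{\alpha,\lambda}=0$, then $V_\lambda|_\pan=I|_\pan$, and we let $u^\lambda$ be the identity.

Otherwise we choose $\alpha$ with $\ip{\alpha,\lambda}=1$. The panel contains two split flags: $+$, fixed by $U_\alpha$, and $-$, fixed by $U_{-\alpha}$. Thus $T_\pm=U_{\pm\alpha}$. The bundle $V_\lambda|_\pan$ has the basis $mv_+,nv_-$, where $n\in U_\alpha$ and $m\in U_{-\alpha}$. For a non-trivial character $\chi$ of $T_\pm$, let $f^0_\chi\in H_{\pm,\pm}$ be the unit vector in $\ell_0^2$ that transforms by $\chi$ and is positive at $\mp$. For $j\geq1$, let $f^j_\chi$ be the basis vector $\chi$ in the $j$-th summand; it is fixed by $T_\pm$. For $j\geq0$ and $n,m\neq1$, we set
$$
\begin{array}{lll}
(-,+):&h_{-,+}\otimes v_+\mapsto v_-\otimes h_{-,+},\\[3pt]
(+,-):&\multicolumn{2}{l}{h_{+,-}\otimes v_-\mapsto\kappa^{-1/2}\sum_{m'\in U_{-\alpha}}m'v_+\otimes h_{m'+,-},}\\[3pt]
(+,+):&f^{j+1}_\chi\otimes v_+\mapsto v_+\otimes f^j_\chi,&f^0_{\ip{\cdot,m}}\otimes v_+\mapsto mv_+\otimes h_{m+,+},\\[3pt]
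(-,-):&f^j_\chi\otimes v_-\mapsto v_-\otimes f^{j+1}_\chi,&h_{-,n-}\otimes nv_-\mapsto v_-\otimes f^0_{\ip{n,\cdot}^{-1}}.
\end{array}
$$
These four fibres represent the orbits of $U_\alpha\times U_{-\alpha}$ on $\pan\times\pan$. The first has trivial stabilizer. In the second, source and target are irreducible Heisenberg representations of dimension $\kappa$. The formula matches their $U_{-\alpha}$-fixed unit vectors, so it extends to a unitary equivalence. In the last two, the formulas match orthonormal bases and respect the characters of the stabilizer. Hence $u^\lambda$ is a well-defined unitary. The recipe involves no choices, so (M1) holds.

\emph{Proof of} (M2). Only the case $\ip{\alpha,\lambda}=1$ needs an argument. Condition (M2) is symmetric in $\pm\lambda$, and changing the sign of $\lambda$ exchanges $+$ and $-$. By this and (M1), it is enough to consider $(a,b)=(v_-,v_+)$, $(v_+,v_+)$ and $(mv_+,v_+)$ with $m\neq1$.

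In the first case the coefficients of $u^\lambda$ and $u^{-\lambda}$ are $1$ and $\kappa^{-1/2}$, and $d(v_-)=\kappa d(v_+)$. In the second they are the backward and the forward shift. In the third, $u^\lambda_{mv_+,v_+}$ is the rank one map $f^0_{\ip{\cdot,m}}\mapsto h_{m+,+}$. By (M1) we have $u^{-\lambda}_{mv_+,v_+}=u^{-\lambda}_{v_+,m^{-1}v_+}m^{-1}$, which is its adjoint
$$h_{m+,+}\mapsto h_{+,m^{-1}+}\mapsto f^0_{\ip{\cdot,m}}.$$

\emph{Proof of} (M3). By (M1), the operators $\hat x$ and $P$ are intertwiners. So it is enough to check $\iota$ on $V_\nu|_\pan$, where $\pan$ contains two coordinate flags. Let $\pm\alpha$ be its roots.

Suppose that $\alpha\neq\pm(\lambda-\mu)$. Then one of $V_\lambda|_\pan$ and $V_\mu|_\pan$ is $I|_\pan$, with $u$ the identity. The other is $V_\nu|_\pan$, with the same formulas for $u$. Hence the natural identification $j:V_\nu|_\pan\to V_\lambda|_\pan\otimes V_\mu|_\pan$ is an intertwiner. It satisfies $jv_w=v_w\otimes v_w$, and $jx=\hat xj$ for $x\in U_{\pm\alpha}$. The group $U_{\mu-\lambda}$ fixes both coordinate flags of $\pan$ or neither, so $\|P(v_w\otimes v_w)\|$ is the same for both. Thus $\iota$ is a multiple of $Pj$ on $V_\nu|_\pan$.

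Suppose that $\alpha=\lambda-\mu$. Then $V_\nu|_\pan=I|_\pan$ and $V_\mu|_\pan=V_{-\lambda}|_\pan$, again with the same formulas for $u$. We have
$$\iota v_+=\kappa^{-1/2}\sum_{m\in U_{-\alpha}}mv_+\otimes mv_+,\qquad\iota v_{n-}=nv_-\otimes nv_-\quad(n\in U_\alpha).$$
This is a multiple of the part of~\eqref{cup} with $a\in V_\lambda|_\pan$. Since $u^{\pm\lambda}$ preserve pairs of panels, it is an intertwiner.
\end{proof}

\subsection{The Quantum Group $\E$}\label{group}

From here until \S\ref{propT}, we take $k=\mathbb F_2$ and write $x_{ij}=1+E_{ij}$. The stabilizer of $o$ is the group $U=\ip{x_{12},x_{23}}$ of order $8$, and $|G|=168$. Identifying $k^3$ with $\mathbb F_8$ gives a subgroup $\Gamma=\mathbb F_8^\times\rtimes\mathrm{Gal}(\mathbb F_8/\mathbb F_2)$ of order $21$. Since $21$ and $8$ are coprime, $\Gamma$ acts simply transitively on $X$.

Given a module $H$, we use $\Gamma$ to identify the fibres over each $\Gamma$-orbit in $X\times X$. The sum over the orbits is the Hilbert space
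$$\mathcal H=\bigoplus_{x\in X}H_{x,o}.$$
It carries an action of $U$, and the projections $\delta_x$ onto the summands. Let $D$ be the span of the $g\delta_x$, $g\in U$. Each coefficient $u^Y_{a,b}$ becomes an operator on $\mathcal H$. By simple transitivity, both $H\otimes Y$ and $Y\otimes H$ are sums of $\dim Y$ copies of $\mathcal H$, so the matrix $(u^Y_{a,b})$ is unitary. The coefficients of the bundles $I_g$ span $D$.

Every module is a direct sum of separable ones. We now take $H$ to be the sum of one module from each separable isomorphism class. Let $\C[\E]$ be the $*$-algebra of operators on $\mathcal H$ generated by all coefficients, and let $A=C(\E)$ be its norm closure.

\begin{prop}
The formula $\Delta(u^Y_{a,b})=\sum_cu^Y_{a,c}\otimes u^Y_{c,b}$ makes $A$ the $C^*$-algebra of a compact matrix quantum group $\E$.
\end{prop}

\begin{proof}
A $\Gamma$-orbit in $X^3$ is the same as a pair of $\Gamma$-orbits in $X^2$. So the Hilbert space attached to the module $H\otimes H$ is $\mathcal H\otimes\mathcal H$. This module gives a representation of $A$, which is $\Delta$ by~\eqref{cop}. The algebra is generated by the entries of the finitely many unitary matrices $u^\lambda$ and $u^{I_g}$. Their entrywise adjoints are similar to $u^{-\lambda}$ and $u^{I_{g^{-1}}}$, by (M2) and by definition, and hence are invertible. These are the axioms of~\cite{wor2}.
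\end{proof}

The modules $\chi_t$ are characters of $A$, and they form a subgroup of $\E$. Right translation $\beta_t=(\mathrm{id}\otimes\chi_t)\Delta$ fixes $D$ and multiplies $u^\lambda_{a,b}$ by the value of $t$ at the weight of $b$.

Let $J\subset A$ be the ideal generated by $\delta_{321}$. It contains $\delta_x$ for every flag $x$ opposite to $o$, that is, for $x\in U\cdot321$. A flag $w\in W$ of length $l$ is joined to $o$ by a chain of $l$ panels, and by no shorter chain. Taking tensor products of at most three modules from Proposition~\ref{panel}, we see that
\begin{equation}\label{nonzero}
\delta_{321}\neq0,\qquad\delta_w\notin J\quad\text{for }w\in W\setminus\{321\}.
\end{equation}

\subsection{Two Commuting Isometries}\label{isoms}

For $a\in V_\lambda$, write $[a]=u^\lambda_{a,v_o}\in A$. For $\xi\in V_\lambda\otimes V_\mu$, write $[\xi]=u_{\xi,v_o\otimes v_o}$, so that $[a\otimes a']=[a'][a]$ by~\eqref{prod}.

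If $\lambda\in\{\varepsilon_3,-\varepsilon_1\}$, then $U=N_{-\lambda}(U\cap L_\lambda)$. For these $\lambda$ we define $\Theta_\lambda\in A$ by
$$\Theta_\lambda\delta_{nz}=|N_{-\lambda}z|^{1/2}[nv_z],\qquad z\in X^\lambda,\ n\in N_\lambda.$$
Put $R=\Theta_{\varepsilon_3}$ and $S=\Theta_{-\varepsilon_1}$. Then $\beta_t(R)=t_1R$ and $\beta_t(S)=t_2S$.

Duality followed by the permutation $(13)$ preserves the class of modules and fixes $o$. It exchanges
$$R\leftrightarrow S,\qquad x_{12}\leftrightarrow x_{23},\qquad213\leftrightarrow132,\qquad231\leftrightarrow312.$$
We call this the \emph{color symmetry}. Below, a product of subspaces of $A$ means the linear span of the products.

\begin{lem}\label{theta}
The algebra $\C[\E]$ is generated by $D$, $R$ and $S$ as a $*$-algebra. Each $\Theta=\Theta_\lambda$ is an isometry commuting with $U\cap L_\lambda$. For $z\in X^\lambda$, $n\in N_\lambda$, and $m\in N_{-\lambda}$ fixing $z$, we have
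\begin{gather}
m\Theta\delta_{nz}=\ip{n,m}\Theta\delta_{nz},\qquad\delta_z=\sum_{x\in N_\lambda z}\Theta\delta_x\Theta^*,\label{ck}\\
\delta_zD\Theta\subseteq\sum_{x\in N_\lambda z}\Theta\delta_xD.\label{push}
\end{gather}
\end{lem}

\begin{proof}
As $U$ fixes $v_o$, condition (M1) shows that $\Theta$ commutes with $U\cap L_\lambda$ and that $[ma]=m[a]$ for all $m\in N_{-\lambda}$. This gives the first identity in~\eqref{ck}. Together with $\sum_a[a]^*[a]=1$, it also shows that $\Theta$ maps $H_{nz,o}$ isometrically into $H_{z,o}$. For distinct flags $nz$ the ranges belong to distinct characters, by (F3). So $\Theta$ is an isometry. Since $u^\lambda$ is surjective, $H_{z,o}$ is spanned by the ranges of the coefficients $u_{v_z,nv_o}=[nv_z]n$. This proves the second identity.

For~\eqref{push}, we only need to consider $\delta_zm\Theta$ with $m\in N_{-\lambda}$. It vanishes unless $m^{-1}z$ is split. In that case $m$ fixes $z$, and~\eqref{ck} applies.

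Every basis vector of every $V_\mu$ comes from some $v_o$ by basic symmetries. Hence $\C[\E]$ is generated by $D$ and the elements $[a]$, $a\in V_\mu$. For $\mu=\varepsilon_3,-\varepsilon_1$, these lie in $D\Theta_\mu D$. For the opposite weights they are multiples of the adjoints, by (M2). Finally $\pm\varepsilon_2=\mp\varepsilon_1\mp\varepsilon_3$, and for these weights $[a]$ is a multiple of $[\iota a]$, by~\eqref{int} applied to $\iota^*$.
\end{proof}

\begin{lem}\label{rel}
We have $RS=SR$, and $Rx_{13}S\delta_w=Sx_{13}R\delta_w$ for $w=231,312$. Moreover, $\C[\E]$ is spanned by the elements $\omega\omega'^*$, where $\omega$ and $\omega'$ are products of elements of $D\cup\{R,S\}$.
\end{lem}

\begin{proof}
Let $\lambda=-\varepsilon_1$, $\mu=-\varepsilon_2$, $\nu=\varepsilon_3$, and put $\iota=\iota_{\lambda,\mu}$ and $\iota'=\iota_{\mu,\lambda}$. Their ranges are fixed by $x_{12}\otimes x_{12}$ and by $x_{21}\otimes x_{21}$ respectively. Consider the intertwiner
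$$F=(\iota^*\otimes1)(1\otimes\iota'):V_\lambda\otimes V_\nu\to V_\lambda\otimes V_\mu\otimes V_\lambda\to V_\nu\otimes V_\lambda.$$
We have $F^*(v_o\otimes v_o)=2^{-1/2}v_o\otimes v_o$, so~\eqref{int} gives
\begin{equation}\label{flip}
[\xi]=\sqrt2\,[F\xi].
\end{equation}
On $V_\lambda\otimes V_\mu$, the operator $1\otimes x_{21}$ anticommutes with $x_{12}\otimes x_{12}$. Therefore
\begin{equation}\label{kill}
\iota^*(1\otimes x_{21})\iota=0.
\end{equation}

We write $\doteq$ for equality up to a positive factor. Let $w\in W$. If $x_{21}$ fixes $w$, then $\iota'v_w=v_w\otimes v_w$. Otherwise $\iota v_w=v_w\otimes v_w$, and~\eqref{kill} removes the second term of $\iota'v_w\doteq(1+x_{21}\otimes x_{21})(v_w\otimes v_w)$. In both cases,
$$F(v_w\otimes v_w)\doteq v_w\otimes v_w.$$

The lower triangular group acts on the source and the target of $F$. Its elements $x_{21},x_{31},x_{32}$ act on the source by $x_{21}\otimes1$, $x_{31}\otimes1$, $x_{32}\otimes x_{32}$, and on the target by $x_{21}\otimes x_{21}$, $x_{31}\otimes1$, $x_{32}\otimes1$. Lemma~\ref{iota} shows that $F$ is equivariant. For $x_{21}$ one uses that $x_{21}\otimes1\otimes1=x_{21}\otimes x_{21}\otimes x_{21}$ on the range of $1\otimes\iota'$.

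Every flag has the form $gw$, with $w\in W$ and $g=x_{21}^ax_{31}^bx_{32}^c=x_{31}^{b'}x_{32}^cx_{21}^a$. Applying $g$ to the last display gives
$$F\big(x_{21}^ax_{31}^bv_{x_{32}^cw}\otimes x_{32}^cv_w\big)\doteq x_{31}^{b'}x_{32}^cv_{x_{21}^aw}\otimes x_{21}^av_w.$$
By~\eqref{flip}, $RS\delta_{gw}\doteq SR\delta_{gw}$. Both sides are partial isometries, so they are equal. Thus $RS=SR$.

Next let $y=x_{13}\cdot312=x_{31}\cdot132$. The expression $\xi=x_{13}v_{312}\otimes x_{31}v_{132}$ defines a vector both in the source and in the target of $F$. We have
$$\iota'(x_{31}v_{132})\doteq(1+x_{21}\otimes x_{21})(v_y\otimes x_{31}v_{132}),\qquad x_{13}v_{312}\otimes v_y=\iota(x_{13}v_{312}).$$
So $F\xi\doteq\xi$ by~\eqref{kill}. As before, \eqref{flip} gives $Rx_{13}S\delta_{312}=Sx_{13}R\delta_{312}$. The case of $231$ follows by color symmetry.

Finally, put $E_R=DRD$ and $E_S=DSD$. By~\eqref{push} we have $E_R^*E_R\subseteq D$, and by~\eqref{ck} and (F1) we have $1\in E_RE_R^*$. The same holds for $S$. The space $RDS$ lies in the span of the $[\xi]D$ with $\xi\in V_\lambda\otimes V_\nu$, so~\eqref{flip} gives $E_RE_S\subseteq E_SE_R$. Hence
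$$E_S^*E_R\subseteq E_S^*E_RE_SE_S^*\subseteq E_S^*E_SE_RE_S^*\subseteq E_RE_S^*.$$
Taking adjoints gives $E_R^*E_S\subseteq E_SE_R^*$. So in any product, all adjoints can be moved to the right.
\end{proof}

\subsection{The Colored Graph of $C(\E)$}

The decompositions~\eqref{ck} for $R$ and $z\in W$ are governed by the following orbits of $N_{\varepsilon_3}=\ip{x_{31},x_{32}}$.
\begin{equation}\label{orbits}
\begin{array}{c|l}
w&N_{\varepsilon_3}w\setminus\{w\}\\\hline
321,\ 312&\text{empty}\\
231&x_{23}\cdot321\\
132&x_{13}\cdot312\\
213&x_{13}\cdot231,\quad x_{23}\cdot312,\quad\text{one flag opposite to }o\\
123&x_{23}\cdot132,\quad\text{two flags opposite to }o
\end{array}
\end{equation}
The table for $S$ follows by color symmetry. An entry $gw'$ in row $w$, with $g\in U$, gives a partial isometry $Rg\delta_{w'}$ from $\delta_{w'}$ into $\delta_w$. Apart from the last two flags in the last row, the entries are exactly the red edges of $\Su$ that are not loops.

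Let $J_0\subset A_0$ be the ideal generated by $P_{321}$. Then $A_0/J_0$ is the algebra of the $2$-graph with $321$ deleted. Put $\delta_W=\sum_{w\in W}\delta_w$.

\begin{prop}\label{graph}
There is an equivariant isomorphism $A_0/J_0\to\delta_W(A/J)\delta_W$. It sends $P_w$ to $\delta_w$, the loops at $w$ to $R\delta_w$ and $S\delta_w$, and the other edges to
$$Rx_{13}\delta_{312},\quad Rx_{13}\delta_{231},\quad Rx_{23}\delta_{312},\quad Rx_{23}\delta_{132},$$
$$Sx_{13}\delta_{231},\quad Sx_{13}\delta_{312},\quad Sx_{12}\delta_{231},\quad Sx_{12}\delta_{213}.$$
\end{prop}

\begin{proof}
The Cuntz--Krieger relations for each color follow from~\eqref{ck} and~\eqref{orbits}. We check the factorization rules. The rules for two loops and the rules~\eqref{rules} hold by Lemma~\ref{rel}. Up to color symmetry, the remaining ones are
\begin{align*}
231\to132:&&R\cdot Sx_{12}\delta_{231}&=Sx_{12}\cdot R\delta_{231},\\
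132\to123:&&Rx_{23}\cdot S\delta_{132}&=S\cdot Rx_{23}\delta_{132},\\
231\to123:&&Rx_{23}\cdot Sx_{12}\delta_{231}&=Sx_{12}\cdot Rx_{13}\delta_{231}.
\end{align*}
Recall that $R$ commutes with $x_{12}$ and $S$, and that $S$ commutes with $x_{23}$. This gives the first two. For the third we also use $x_{23}x_{12}=x_{12}x_{13}x_{23}$, and $x_{23}\delta_{231}=\delta_{231}$ modulo $J$, which follows from~\eqref{ck}.

We thus have an equivariant homomorphism. It is injective by~\eqref{nonzero} and the gauge-invariant uniqueness theorem~\cite[Theorem 3.4]{kp}.

Every flag lies in the $U$-orbit of exactly one $w\in W$. So $\delta_WA\delta_W$ is generated by $\delta_WD\delta_W$ and the spaces $\delta_WD\Theta D\delta_W$. By~\eqref{push}, modulo $J$ it is generated by the images of the edges and the elements $x\delta_w$, where $x\in\{x_{12},x_{13},x_{23}\}$ fixes $w$. By~\eqref{ck}, each such $x\delta_w$ is a signed sum of range projections of edges. Hence the homomorphism is onto.
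\end{proof}

To treat one vertex at a time, we use the following notion. Let $B$ be a separable unital $C^*$-algebra with an action $\beta$ of $\T^2$. A \emph{toral projection} is a non-zero invariant projection $e$, together with commuting unitaries $u_1,u_2$ that generate $eBe$ and satisfy $\beta_t(u_i)=t_iu_i$. Then $eBe\cong C(\T^2)$. Let $\mathcal I$ be the ideal generated by $e$, and let $\pi$ be the irreducible representation of $B$ induced from the character $u_1,u_2\mapsto1$. Then $\pi(e)$ has rank one and $\pi(\mathcal I)=\K$. Let $\tau$ be the induced map from $B/\mathcal I$ to the Calkin algebra.

With their loops, $P_{321}$ is toral in $A_0$, and $P_{231}$ and $P_{312}$ are toral in $A_0/J_0$. By Proposition~\ref{graph}, $\delta_{231}$ and $\delta_{312}$ are toral in $A/J$. In all these cases we write $\pi_w$ and $\mathcal I_w$ for the representation and the ideal. The ideals $\mathcal I_{231}$ and $\mathcal I_{312}$ are orthogonal.

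\begin{lem}\label{top}
The projection $\delta_{321}\in A$ is toral, with unitaries $R\delta_{321}$ and $S\delta_{321}$. For both $A$ and $A_0$, the representation $\pi_{321}$ sends the red loop at $231$ and the blue loop at $312$ to unilateral shifts. It sends the other two loops at these vertices to the vertex projections.
\end{lem}

\begin{proof}
For $A_0$, the representation $\pi_{321}$ is~\eqref{ops}, and the claim can be read off.

Consider $A$. By~\eqref{ck} and~\eqref{orbits}, $R\delta_{321}$ and $S\delta_{321}$ are commuting unitaries of the corner. By~\eqref{push}, $\delta_{321}D\Theta\subseteq\Theta\delta_{321}D$. Also $\delta_{321}D\delta_{321}=\C\delta_{321}$. The spanning set of Lemma~\ref{rel} now shows that the two unitaries generate the corner.

Let $\eta$ be a unit vector in the range of $\pi_{321}(\delta_{321})$. By the same argument, the vectors $\omega\eta$ span a dense subspace, where $\omega$ is a product of elements of $D\cup\{R,S\}$. From~\eqref{push} we get
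$$\delta_{231}DR\subseteq R\delta_{231}D+Rx_{23}\delta_{321}D,\qquad\delta_{231}DS\subseteq S\delta_{231}D.$$
So the range of $\delta_{231}$ is spanned by the vectors $R^iS^jRx_{23}\eta=R^{i+1}x_{23}\eta$, $i,j\geq0$. They are fixed by $S$. They are orthonormal as $i$ varies, since $Rx_{23}\eta$ is orthogonal to the range of $R\delta_{231}$. The vertex $312$ is treated by color symmetry.
\end{proof}

\subsection{Proof that $C(\E)\cong C^*(\Su)$}\label{iso}

\begin{lem}\label{lift}
Let $e\in B$ and $e'\in B'$ be toral, and let $\varphi:B/\mathcal I\to B'/\mathcal I'$ be an equivariant isomorphism. Suppose that a unitary between the two Hilbert spaces conjugates $\tau$ to $\tau'\varphi$. Then $\varphi$ lifts to an equivariant isomorphism $B\to B'$, under which $\pi$ and $\pi'$ are unitarily equivalent.
\end{lem}

\begin{proof}
The representations $\pi\beta_t$, $t\in\T^2$, run through the spectrum of $\mathcal I$ without repetition. So $b\mapsto(\pi\beta_t(b))_t$ maps $\mathcal I$ isomorphically onto $C(\T^2,\K)$. It follows that $B$ is the algebra of pairs $(b,f)$, where $b\in B/\mathcal I$ and $f$ is a norm-continuous operator-valued function on $\T^2$ with $f(t)+\K=\tau\beta_t(b)$. The torus acts on $f$ by translation. The same holds for $B'$. Now apply $\varphi$ to $b$ and conjugate $f$ by the given unitary.
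\end{proof}

\begin{lem}\label{quot}
There is an equivariant isomorphism $\varphi:A/J\to A_0/J_0$ that preserves $\pi_{231}$ and $\pi_{312}$ up to unitary equivalence.
\end{lem}

\begin{proof}
Conjugation by $RS$ is an equivariant isomorphism of $A$ onto its corner given by $RSS^*R^*$. The projection $SS^*$ is the sum of the $\delta_x$ over
$$X^{-\varepsilon_1}=W\cup\{x_{23}\cdot132,\ x_{23}\cdot312,\ x_{23}\cdot321\}.$$
By~\eqref{orbits}, $RSS^*R^*=\delta_W-p_1-p_2$ modulo $J$, where $p_1$ and $p_2$ are the range projections of the red edges $231\to213$ and $312\to132$. Put $B=A_0/J_0$. Proposition~\ref{graph} gives
$$A/J\cong(1-p_1-p_2)B(1-p_1-p_2),$$
and this isomorphism preserves the loops at $231$ and $312$.

Compare $B'=(1-p_1)B(1-p_1)$ with $B$, using the toral projection $P_{231}$. As $p_1\in\mathcal I_{231}$, the two quotients coincide. The representation $\pi_{231}$ is infinite-dimensional and $\pi_{231}(p_1)$ has rank one. So the two maps to the Calkin algebra have the same kernel and define the same extension class of their image. This image is a quotient of $A_0$ and thus has a character. Lemmas~\ref{bdf} and~\ref{lift} give an equivariant isomorphism $B'\cong B$ preserving $\pi_{231}$. It also preserves $\pi_{312}$, which factors through the quotient. The same argument with $P_{312}$ and $p_2$ identifies $(1-p_2)B'(1-p_2)$ with $B'$.
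\end{proof}

Let $\tau$ and $\tau_0$ be the maps to the Calkin algebra defined by $\delta_{321}\in A$ and $P_{321}\in A_0$. It remains to compare $\tau$ with $\tau_0\varphi$.

\begin{lem}\label{ker}
The maps $\tau$ and $\tau_0\varphi$ have the same kernel $\mathcal N$. It is the ideal of
$$\mathcal I_{231}\oplus\mathcal I_{312}\cong C(\T^2,\K)\oplus C(\T^2,\K)$$
that consists of the pairs of functions vanishing on $\T\times\{1\}$ and on $\{1\}\times\T$ respectively.
\end{lem}

\begin{proof}
By Lemma~\ref{top}, both kernels meet $\mathcal I_{231}\oplus\mathcal I_{312}$ in the stated ideal. In particular, both are annihilated by the representations $\pi_{231}\beta_{(\zeta,1)}$, $\zeta\in\T$. By Lemma~\ref{quot}, it is enough to show in $A_0/J_0$ that the common kernel of these representations lies in $\mathcal I_{231}\oplus\mathcal I_{312}$.

We get $\pi_{231}\beta_{(\zeta,1)}$ from~\eqref{ops} by applying the character $s\mapsto\zeta$ to the third factor. Applying also $s\mapsto\zeta'$ to the first factor gives the irreducible representation in which the loops at $132$ take the values $(\zeta,\zeta\zeta')$. Applying it instead to the second factor gives the one in which the loops at $213$ take the values $(\zeta',\bar\zeta\zeta')$. Applying characters to all three factors gives all characters of $A_0$. These are all the irreducible representations that vanish on $\mathcal I_{231}\oplus\mathcal I_{312}$.
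\end{proof}

\begin{lem}\label{class}
The maps $\tau$ and $\tau_0\varphi$ have the same class in $K^1((A/J)/\mathcal N)$.
\end{lem}

\begin{proof}
Let $B$ be one of $A$, $A_0$, their quotients by $J$, $J_0$, or the ideals $\mathcal I_w$. It has a finite invariant composition series with one subquotient $C(\T^2,\K)$ or $C(\T^2)$ for each of its vertices. Hence $B$ is of type I and satisfies the UCT. The algebra $B\rtimes\T^2$ is an iterated extension of copies of $\K$, so it is AF. The $\Z[\Z^2]$-module $M(B)=K_0^{\T^2}(B)$ is free abelian on the classes $[w]$ of the vertices.

By Takai duality, $B$ is stably a crossed product of this AF algebra by $\Z^2$. Kasparov's spectral sequence~\cite[6.10]{kas}, as in~\cite{ev}, gives a natural isomorphism and a natural exact sequence
\begin{equation}\label{ss}
\begin{gathered}
K_1(B)\cong H_1(\Z^2,M(B)),\\
0\to H_0(\Z^2,M(B))\to K_0(B)\to H_2(\Z^2,M(B))\to0.
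\end{gathered}
\end{equation}

\emph{The modules.} Write the generators of $\Z^2$, suitably oriented, as $1+\mathsf r$ and $1+\mathsf b$. The Cuntz--Krieger relations, and~\eqref{ck} with~\eqref{orbits}, give $\mathsf r[321]=\mathsf b[321]=0$ and
$$
\begin{array}{c|ccccc}
w&123&213&132&231&312\\\hline
\mathsf r[w]&[132]+c[321]&[231]+[312]+[321]&[312]&[321]&0\\
\mathsf b[w]&[213]+c[321]&[231]&[231]+[312]+[321]&0&[321]
\end{array}
$$
where $c=0$ for $A_0$ and $c=2$ for $A$. Replacing $[123]$ by $[123]-c[231]-c[312]$ shows that $M(A)\cong M(A_0)$.

The module $M(A_0)$ is generated by $[123]$, so it is a quotient ring of $\Z[\mathsf r,\mathsf b]$ in which $\mathsf r$ and $\mathsf b$ are nilpotent. The classes of the identities of $A$ and $A_0$ both lie in $1+(\mathsf r,\mathsf b)$. They are therefore invertible, and multiplication by them fixes $[321]$. So there is a module isomorphism
$$\Phi:M(A)\to M(A_0),\qquad\Phi[1]=[1],\quad\Phi[321]=[321].$$
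As $[1]$ is a generator, $\Phi$ induces $\varphi_*$ on $M(A/J)$. The table also gives
\begin{equation}\label{hom}
H_0(\Z^2,M(A/J))=\Z,\qquad H_2(\Z^2,M(A/J))=\Z[231]\oplus\Z[312].
\end{equation}

\emph{The classes agree in $K^1(A/J)$.} By~\eqref{ss} and~\eqref{hom}, $K_0(A/J)$ is free. By the UCT, we only have to compare the two index maps $K_1(A/J)\to\Z$. The first vanishes on the image of $K_1(A)$. So does the second, because~\eqref{ss} and $\Phi$ show that $\varphi_*$ carries this image onto the image of $K_1(A_0)$. By the long exact homology sequence, the cokernel of $K_1(A)\to K_1(A/J)$ embeds in $H_0(\Z^2,M(J))=\Z$. It is thus enough to find one element on which both index maps equal $1$.

Choose finite-dimensional representations $E,E'$ of $\T^2$ with $([E]-[E'])[1]=[321]$ in $M(A)$. By $\Phi$, the same equation holds in $M(A_0)$. In $M(A/J)$ the right side vanishes. So, after adding a common summand to $E$ and $E'$, there is an equivariant unitary $v:E\otimes A/J\to E'\otimes A/J$. It is a square matrix, as $A/J$ has a character. A lift of $v$ to $A$ has an equivariant index in $M(J)\subset M(A)$, and this index is $([E]-[E'])[1]=[321]$. Hence $\tau(v)$ has Fredholm index $1$. For the same reason, so does $\tau_0\varphi(v)$.

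\emph{The map $K^1((A/J)/\mathcal N)\to K^1(A/J)$ is injective.} By Lemma~\ref{ker}, $\mathcal N$ is a sum of two copies of $C_0(\T\times\mathbb R)\otimes\K$. Its $K$-groups are free, and $K_0(\mathcal N)=\Z^2$ is generated by the Bott elements of $\mathcal I_{231}$ and $\mathcal I_{312}$. By naturality of~\eqref{ss}, these map to a basis of the group $H_2$ in~\eqref{hom}. So $K_0(\mathcal N)\to K_0(A/J)$ is split injective. By the UCT, $K^0(A/J)\to K^0(\mathcal N)$ is onto. The six-term sequence finishes the proof.
\end{proof}

\begin{prop}\label{isom}
There is a $\T^2$-equivariant isomorphism $C(\E)\cong C^*(\Su)$.
\end{prop}

\begin{proof}
The algebra $(A/J)/\mathcal N$ has a character. By Lemmas~\ref{bdf}, \ref{ker} and~\ref{class}, the maps $\tau$ and $\tau_0\varphi$ are conjugate by a unitary of the Hilbert space. Lemma~\ref{lift} then lifts $\varphi$.
\end{proof}

\subsection{Proof of Property (T)}\label{propT}

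Let $k$ again be any finite field. Let $\mathcal C_k$ be the $C^*$-tensor category whose objects are the words, and whose morphisms are the bundle maps that are intertwiners for every module. We complete it under direct sums and subobjects.

By Proposition~\ref{panel}, an endomorphism of $I$ is constant on panels, so $I$ is simple. The maps~\eqref{cup} for $\pm\lambda$ solve the conjugate equations up to a scalar, so $\mathcal C_k$ is rigid. Morphisms preserve weights because of the modules $\chi_t$, and $V_\lambda^{\otimes n}$ contains the weight $n\lambda$. So there are infinitely many simple objects.

We use the following criterion of Popa and Vaes~\cite[Proposition 5.5]{pv}. The fusion $*$-algebra of a rigid $C^*$-tensor category $\mathcal C$ has a completion $C_u(\mathcal C)$, on which the categorical dimension $\dim_{\mathcal C}$ is a character and $\|[Y]\|\leq\dim_{\mathcal C}Y$. The category has property (T) if and only if $C_u(\mathcal C)$ contains a projection $z\neq0$ with $[Y]z=(\dim_{\mathcal C}Y)z$ for all $Y$.

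\begin{prop}\label{T}
For every finite field $k$, the category $\mathcal C_k$ has property (T). So does $\Rep\E$.
\end{prop}

\begin{proof}
The objects $I_g$ span a copy of $\C[G]$ in the fusion algebra. For a subgroup $K$, let $p_K$ be the average of its elements. An intertwiner $Y\to Y'$ of type $(g,g')$ is the same as a morphism $I_g\otimes Y\to Y'\otimes I_{g'}$.

In particular $I_n\otimes V_\lambda\cong V_\lambda$ for $n\in N_\lambda$, so $V_\lambda\otimes V_{-\lambda}$ contains every such $I_n$. As a Hilbert space it has dimension $\kappa^2|X|$, so it is their direct sum. Thus $V_\lambda$ has categorical dimension $\kappa$. In the situation of Lemma~\ref{iota}, the subobjects $(x\otimes1)\iota V_\nu\cong I_x\otimes V_\nu$, for $x\in U_{\lambda-\mu}$, belong to distinct characters of $U_{\mu-\lambda}$. By dimension they exhaust $V_\lambda\otimes V_\mu$. With $y_\lambda=[V_\lambda]/\kappa$, we therefore have
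$$y_\lambda^*=y_{-\lambda},\qquad y_\lambda y_{-\lambda}=p_{N_\lambda},\qquad y_\lambda y_\mu=p_{U_{\lambda-\mu}}y_{\lambda+\mu},\qquad gy_\lambda=y_{\sigma\lambda}g\quad(g\in\sigma L_\lambda).$$

Let $K_1$ and $K_2$ be the stabilizers of $\ip{e_1}$ and $\ip{e_1,e_2}$, and let $K=K_1\cap K_2$. Let $c$ be the permutation $e_1\mapsto e_2\mapsto e_3\mapsto e_1$, and put $\omega=p_Ky_{\varepsilon_1}c$. Conjugation by $c^{-1}$ maps $L_{\varepsilon_1}N_{-\varepsilon_1}$ to $K_2$ and $(K\cap L_{\varepsilon_1})N_{-\varepsilon_1}$ to $K$. The relations above give
$$\omega=y_{\varepsilon_1}c\,p_K,\qquad\omega^*\omega=\omega\omega^*=p_K,\qquad p_{K_1}\omega=\omega p_{K_2},\qquad\omega^3=p_Ky_{\varepsilon_1}y_{\varepsilon_2}y_{\varepsilon_3}=p_K.$$
So $\omega$ cyclically permutes the projections $a_1=p_K-p_{K_1}$, $a_2=p_K-p_{K_2}$ and $a_0=\omega a_1\omega^*$.

The incidence matrix of the projective plane has singular values $\kappa+1$ and $\sqrt\kappa$. Hence the non-zero spectrum of $a_1+a_2$ is bounded below by $1-\epsilon$, where $\epsilon=\sqrt\kappa/(\kappa+1)<1/2$. Conjugating by $\omega$, we get $(a_i+a_j)^2\geq(1-\epsilon)(a_i+a_j)$ for $i\neq j$. Summing over the three pairs gives
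$$a^2\geq(1-2\epsilon)a,\qquad a=a_0+a_1+a_2.$$
So the projection $z_0\leq p_K$ onto the kernel of $a$ in this corner belongs to $C_u(\mathcal C_k)$. It commutes with $\omega$, and $z_0\leq p_G$ because $K_1$ and $K_2$ generate $G$.

Put $z=z_0(p_K+\omega+\omega^2)/3$. The dimension character equals $1$ on this projection, so $z\neq0$. It is fixed by $G$ and by $\omega$, and hence by every $y_\lambda$. Thus $[Y]z=(\dim_{\mathcal C_k}Y)z$ for all words $Y$. By the norm bound, the same holds for their summands. So $\mathcal C_k$ has property (T).

Now let $k=\mathbb F_2$, and consider the $Q$-system $Q=\bigoplus_{\gamma\in\Gamma}I_\gamma$. Let $\xi:Y\to Y'$ intertwine the representations $u^Y$ and $u^{Y'}$ of $\E$. It is uniquely a sum of operators $\xi_{\gamma,\gamma'}$ of types $(\gamma,\gamma')\in\Gamma\times\Gamma$. In each matrix entry of $\xi u^Y=u^{Y'}\xi$, distinct pairs $(\gamma,\gamma')$ contribute operators between distinct pairs of summands of $\mathcal H$. So $\xi$ intertwines exactly when every $\xi_{\gamma,\gamma'}$ satisfies~\eqref{int}. That is,
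$$\mathrm{Hom}_\E(u^Y,u^{Y'})=\mathrm{Hom}_{Q\text{-}Q}(Q\otimes Y\otimes Q,\,Q\otimes Y'\otimes Q).$$
By~\eqref{prod}, $u^{Y\otimes Q\otimes Y'}$ is the tensor product of the representations $u^{Y'}$ and $u^Y$. Hence $\Rep\E$, with the order of the tensor product reversed, is the category of $Q$-bimodules in $\mathcal C_k$. Property (T) passes to such categories by its invariance under weak monoidal Morita equivalence~\cite{ny2}.
\end{proof}

We can now collect the results.

\begin{thm}\label{main}
The compact matrix quantum group $\E$ has the following properties.
\begin{enumerate}[$(i)$]
\item For every $q\in(0,1)$, there are isomorphisms $C(\E)\cong C^*(\Su)\cong C(SU_q(3))$ that identify the two right translation actions of $\T^2$ with the gauge action.
\item $\E$ is coamenable and not of Kac type, and $\Rep\E$ has property (T).
\item The non-abelian group of order $21$ is a quotient of $\E$. The algebra $\C[\E]$ embeds in no Noetherian ring. Every closed quantum subgroup whose Hopf algebra has no zero divisors is a subgroup of $\T^2$.
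\end{enumerate}
In particular, $\E$ does not have the fusion rules of any connected compact group. So it is not isomorphic, or even monoidally equivalent, to a twisted $q$-deformation of a connected compact Lie group.
\end{thm}

\begin{proof}
Part $(i)$ is Proposition~\ref{isom} together with~\cite{gis2}.

A compact quantum group with a type I $C^*$-algebra is coamenable~\cite{cks}. The isometry $R\in\C[\E]$ is not unitary, by~\eqref{nonzero} and~\eqref{ck}. As the Haar state is faithful on $\C[\E]$, it is not a trace. With Proposition~\ref{T}, this proves $(ii)$.

The non-zero projections $\delta_x$ are the coefficients of $u^I$, and they span a Hopf subalgebra isomorphic to $C(\Gamma)$. The projections $R^j(1-RR^*)R^{*j}$ form an infinite orthogonal family of non-zero idempotents, which a Noetherian ring cannot contain. In a Hopf quotient without zero divisors, the idempotent $\delta_o$ maps to $1$, since its counit is $1$. By~\eqref{ck}, the group $U$ then maps to $1$ as well. So the quotient is generated by the images of $R$ and $S$, which are commuting unitaries, and all its characters are of the form $\chi_t$. This proves $(iii)$.

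Finally, $\Rep\Gamma$ is a non-trivial tensor subcategory of $\Rep\E$ with finitely many simple objects. A connected compact group has no such subcategory, and $q$-deformation and twisting do not change the fusion rules.
\end{proof}

\end{document}
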